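# Super-Brownian Motion with Boundary Local Time Drift and Scaling Limits of Perturbed Branching Random Walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weak existence and uniqueness for the one-dimensional SPDE
$$d_tX_t=\tfrac12\Delta X_t+bL+\sqrt{X_t}\,\dot W,\qquad b\in\mathbb R,$$
whose drift $L$ is the boundary local time of the solution, a random measure carried by the boundary of its zero set. We also find the scaling limits of critical branching random walks with weak on-site perturbations. On the spatial scale $N$, a perturbation of size $N^{-1}$ that saturates at crowded sites produces the discontinuous drift $b_0\mathbf 1_{X=0}+b_1\mathbf 1_{X>0}$. This answers a question of Mytnik and Weinberger. A perturbation felt only at sparsely occupied sites becomes visible at size $N^{2\lambda_0-2}$, where $\lambda_0\approx0.888$ is an eigenvalue of a killed Ornstein–Uhlenbeck process. It produces the drift $bL$, whatever its details. The proofs use no dual process. They rest on a coupling which shows that the semigroup of the particle system is continuously differentiable, uniformly in $N$.

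## 1 Introduction

We consider the SPDE
$$d_tX_t=\tfrac12\Delta X_t+bL+\sqrt{X_t}\,\dot W,\qquad X_0=\mu,\tag{1.1}$$
on $\mathbb R$, where $b\in\mathbb R$, $\dot W$ is space-time white noise and $L$ is the boundary local time of $X$. Mytnik and Weinberger [MW1] proved weak well-posedness of
$$d_tX_t=\tfrac12\Delta X_t+h(X_t)+\sqrt{X_t}\,\dot W\tag{1.2}$$
for the drifts
$$h(u)=b_0\mathbf 1_{u=0}+b_1\mathbf 1_{u>0}+\int_0^\infty e^{-\lambda u}\,\nu(d\lambda),\qquad h(0)\ge0,\tag{1.3}$$
with $\nu$ a finite signed measure. They asked for a branching particle system whose scaling limit has a drift that is discontinuous at zero. We give a class of such systems. We also show that a second regime appears when $b_0$ and $b_1$ vanish, and that it is described by (1.1).

To define $L$, let $\mathcal W_t(x)=t^{-1}F(x/\sqrt t)$ be the very singular solution of $\partial_tV=\frac12\Delta V-\frac12V^2$. Let $-\lambda_0$ be the top eigenvalue of $\frac12\partial_\xi^2-\frac\xi2\partial_\xi-F$ in $L^2$ of the standard Gaussian measure, with normalized eigenfunction $\psi_0>0$. By [MMP],
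$$\alpha:=2\lambda_0-1\in(0,1),$$
and numerically $\alpha\approx0.776$ [HP]. With $p_t$ the heat kernel, put
$$\Psi_t(x)=t^{-\lambda_0}\psi_0(x/\sqrt t)\,p_t(x),\qquad \Lambda_t(\mu,x)=\langle\mu,\Psi_t(x-\cdot)\rangle\,e^{-\langle\mu,\mathcal W_t(x-\cdot)\rangle}.$$
For super-Brownian motion (SBM), Hughes [H] constructed the boundary local time at time $t$ as the limit of $\lambda^{2\lambda_0}X_te^{-\lambda X_t}dx$. Its mean density is a constant multiple of $\Lambda_t(\mu,\cdot)$. For a general process we set
$$L(ds,dx)=\lim_{\delta\downarrow0}\Big(\frac1\delta\int_0^\delta\Lambda_r(X_s,x)\,dr\Big)ds\,dx,\tag{1.4}$$
just as Brownian local time is the limit of $\int p_\delta(B_s)\,ds$. The state space $\mathcal M$, which contains all measures with bounded density, is defined in Section 2.

**Theorem 1.1.** *Let $b\in\mathbb R$ and $\mu\in\mathcal M$. Then (1.1) has a weak solution in the sense of Definition 3.1, and it is unique in law. The solution is a Markov process with a jointly continuous density on $(0,\infty)\times\mathbb R$. In this region $L$ is supported on the boundary of $\{(t,x):X_t(x)=0\}$. If $\mu\ne0$, then $\mathbb P(L\ne0)>0$.*

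Now consider particles on $\mathbb Z$, with occupation numbers $\eta_t(x)$. Each particle jumps to a uniformly chosen neighbour at rate $1$, dies at rate $\frac12$ and splits into two at rate $\frac12$. We call this the *free* system. In the *perturbed* system, a site with $n$ particles also gains one at rate $h_N^+(n)/N$ and loses one at rate $h_N^-(n)/N$. Here $h_N^\pm\ge0$ are bounded and $h_N^-(0)=0$. Set
$$X^N_t=N^{-2}\sum_{x\in\mathbb Z}\eta_{N^2t}(x)\,\delta_{x/N}.$$

**Theorem 1.2.** *There are constants $c_k>0$, $k\ge1$, such that $\sum_kc_kk^{-\beta}<\infty$ if and only if $\beta>\alpha$, and such that the following holds. Let $h_N^\pm=N^\alpha g^\pm$, where $g^\pm(0)=0$ and $0\le g^\pm(n)\le Cn^{-\beta}$ for some $\beta>\alpha$. If $X_0^N\to\mu$, then $X^N$ converges in law to the solution of (1.1) with*
$$b=\sum_{k\ge1}c_k\big(g^+(k)-g^-(k)\big).$$

**Theorem 1.3.** *Let $h=h^+-h^-$ be as in (1.3), and let $f\ge0$ be bounded and continuous. Suppose that the $h_N^\pm$ are uniformly bounded, that $h^\pm_N(0)\to h^\pm(0)$, and that $h_N^\pm(n_N)\to h^\pm(u)$ whenever $n_N/N\to u\in(0,\infty)$. If $X_0^N\to f\,dx$, then $X^N$ converges in law to the solution of (1.2) started from $f$.*

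All three results follow from one invariance principle, Theorem 3.2. It says that a subcritical perturbation influences the limit only through its expectation under the free dynamics. We do not treat the borderline decay $\beta=\alpha$, pathwise uniqueness, or long-time behaviour.

### 1.1 SPDEs with irregular drift

Local time drifts go back to skew Brownian motion, which is also a limit of perturbed random walks [HS]. For the stochastic heat equation with additive noise they were treated in [ABLM]. For degenerate noise, the closest results are [MW1, MW2] for SBM and [BMS, KT] for Wright–Fisher noise. In those four papers the drift is a bounded function of the solution.

The Dawson–Girsanov theorem does not apply to (1.1), because $L$ is singular with respect to $X_t(x)\,dt\,dx$. The duality of [MW1] covers the natural approximations $\lambda^\alpha e^{-\lambda u}\mathbf 1_{u>0}$, but the jump rate of the dual process diverges with $\lambda$.

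### 1.2 Particle systems and the zero set

Scaling limits of SBM type with regular drifts were obtained in [MT, DP], among many other papers. Branching random walks in which isolated particles behave differently were studied in [BS]. The exponent $\lambda_0$ was discovered in [MMP], and it determines the dimension of the boundary of the zero set of SBM [MMP, HP]. Section 5 carries the spectral analysis of [MMP] over to the lattice.

Two further ideas are borrowed. Obtaining uniqueness from a solution of the backward equation is the method of Stroock and Varadhan [SV]. Following the effect of the drift through successive generations of immigrant families is related to the branching bounds in [BMS, MW1] and to the layer decomposition in [MW2].

### Organization of the Article

Section 2 fixes notation, Section 3 states the invariance principle, and Section 4 gives examples. Section 5 analyses the free system and Section 6 develops the coupling. Existence and uniqueness are proved in Sections 7 and 8. Theorems 1.1–1.3 are deduced in Section 9.

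### Convention for Constants

The letters $C$ and $c$ denote positive constants that may change between lines. They do not depend on $N$ or on $\lambda$. We write $a\asymp a'$ if $ca\le a'\le Ca$.

## 2 Notation

1. We use the weights $\varrho(x)=(1+x^2)^{-5/8}$ and $\vartheta(x)=(1+x^2)^{-3/4}$. Both are integrable, and $\vartheta=o(\varrho)$.
2. $\mathcal M_R$ is the vaguely compact set of measures with $\langle\mu,\varrho\rangle\le R$, and $\mathcal M=\bigcup_R\mathcal M_R$. We write $\mu_N\to\mu$ for vague convergence within some $\mathcal M_R$. Processes converge in the Skorohod space over the vague topology.
3. $m=N^{-2}$ is the mass of a particle, $\mathbb Z_N=N^{-1}\mathbb Z$, and $n_t(x)=\eta_{N^2t}(Nx)$. The rescaled configurations in $\mathcal M$ form the set $\mathcal M^N$. For fixed $N$, the particle system and the couplings below are well defined on $\mathcal M^N$ by the standard construction of [LS].
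4. $\mathbb E_\mu$ and $P^N_t$ refer to the perturbed system, and $\mathbb E^0_\mu$ and $P_t^{0,N}$ to the free system. $P^0_t$ is the semigroup of SBM.
5. The drift measures are
$$A^{N,\pm}(ds,dx)=h_N^\pm(n_s(x))\,ds\;N^{-1}\sum_{y\in\mathbb Z_N}\delta_y(dx),\qquad \bar A^N=A^{N,+}+A^{N,-}.$$
They are also defined along the free system. In the perturbed system, the additional births and deaths, called *events*, occur with intensity $m^{-1}\bar A^N$. We write $A_t(\phi)=\int_0^t\int\phi\,dA$.
6. For a function $G$ of a measure, $\operatorname{Lip}G$ is the least constant with $|G(\mu)-G(\mu')|\le\operatorname{Lip}G\,\langle|\mu-\mu'|,\vartheta\rangle$. We set $\|G\|=\|G\|_\infty+\operatorname{Lip}G$ and $D_xG(\mu)=m^{-1}\big(G(\mu+m\delta_x)-G(\mu)\big)$.

## 3 Proof Outline

We describe a drift by kernels $\Phi^\pm_t(\mu,x)\ge0$, and write $\Phi^\pm_{[\delta]}=\delta^{-1}\int_0^\delta\Phi^\pm_r\,dr$.

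**Definition 3.1 (Weak solution).** Let $X$ be an adapted, vaguely continuous process with $X_0=\mu$ and $\mathbb E\sup_{s\le t}\langle X_s,\varrho\rangle<\infty$ for all $t$. It solves $\mathrm{MP}(\Phi^+,\Phi^-)$ if there are random measures $A^\pm$ on $\mathbb R_+\times\mathbb R$ such that the following hold, with $A=A^+-A^-$.

(a) For continuous $\phi$ with $|\phi|\le\varrho$, the process $A^\pm_t(\phi)$ is continuous, and for each $t$
$$\int_0^t\!\!\int\phi(x)\,\Phi^\pm_{[\delta]}(X_s,x)\,dx\,ds\to A_t^\pm(\phi)\quad\text{in }L^1\text{ as }\delta\downarrow0.$$

(b) For $\phi\in C_c^\infty$, the process $\langle X_t,\phi\rangle-\langle\mu,\phi\rangle-\int_0^t\langle X_s,\frac12\phi''\rangle ds-A_t(\phi)$ is a martingale with quadratic variation $\int_0^t\langle X_s,\phi^2\rangle ds$.

A *weak solution of (1.1)* is such a process for which (1.4) holds in the sense of (a), and (b) holds with $A=bL$.

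We impose two conditions. Both concern only the free system.

**(K)** There are $K<\infty$ and $\gamma\in(0,1]$ such that $h_N^++h_N^-\le KN^{1-\gamma}$ and
$$\mathbb E^0_\mu\,\bar A^N\big([0,\rho^2]\times[x-\rho,x+\rho]\big)\le K\rho^{2+\gamma}$$
for all $N$, $\mu\in\mathcal M^N$, $x\in\mathbb R$ and $1/N\le\rho\le1$.

**(C)** If $t_N\to t>0$, $\mu_N\to\mu$ and $x_N\to x$, then $\mathbb E^0_{\mu_N}h_N^\pm(n_{t_N}(x_N))\to\Phi_t^\pm(\mu,x)$.

**Theorem 3.2.** *Assume (K) and (C). For each $\mu\in\mathcal M$, the problem $\mathrm{MP}(\Phi^+,\Phi^-)$ has a solution. It is unique in law and Markov. If $X_0^N\to\mu$, then $X^N$ converges in law to this solution.*

The exponent in (K) has a simple meaning. Add one particle to the system. Its family reaches parabolic distance $\rho$ with probability of order $m\rho^{-2}$. It can then influence at most about $m^{-1}\rho^{2+\gamma}$ events. Summing over dyadic $\rho\le\sqrt t$, the particle changes $O(t^{\gamma/2})$ events on average by time $t$. The differences it causes therefore form a subcritical cascade.

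This gives uniform bounds on $D_xP^N_tG$, and also its equicontinuity. Any limit $U_t$ of $P_t^NG$ is thus continuously differentiable. We then show that $U_{t-s}(X_s)$ is a martingale for every solution $X$. For (1.1), condition (K) holds with $\gamma=1-\alpha$.

Under (K), small times and large $|x|$ contribute uniformly little to $\mathbb E^0_\mu\bar A^N_\delta(\varrho)$. Hence (C) gives
$$\mathbb E^0_{\mu_N}A^{N,\pm}_\delta(\phi_N)\to\delta\int\Phi^\pm_{[\delta]}(\mu,x)\phi(x)\,dx\tag{3.1}$$
whenever $\mu_N\to\mu$, $|\phi_N|\le C\varrho$ and $\phi_N\to\phi$ locally uniformly.

## 4 Examples

### 4.1 Discontinuous drift

Let $h_N^\pm=g^\pm$ be fixed convergent sequences. Theorem 1.3 gives the drift $b_0\mathbf 1_{X=0}+b_1\mathbf 1_{X>0}$, with $b_0=g^+(0)$ and $b_1=g^+(\infty)-g^-(\infty)$. For instance, immigration at rate $1/N$ onto empty sites gives $\mathbf 1_{X=0}$. Every drift in (1.3) arises, by taking $h_N^\pm(n)$ to be the positive and negative parts of $h(n/N)$.

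### 4.2 Isolated particles

Give a particle that is alone on its site an additional splitting rate $\varepsilon$. On the scale $N=1/\varepsilon$ this has no effect, by Theorem 1.3. Theorem 1.2 shows that the right scale is
$$N=\varepsilon^{-1/(2-2\lambda_0)}\approx\varepsilon^{-4.5},$$
and that the limit is (1.1) with $b=c_1$. An additional death rate gives $b=-c_1$. In that case mass is removed only where the density vanishes.

## 5 Non-linear Parabolic Equations

### 5.1 The very singular solution

Let $V(\mu)$ be the solution of
$$\partial_tV=\tfrac12\Delta V-\tfrac12V^2\tag{5.1}$$
with initial value $\mu$. We use the following facts from [BPT, KP, MV].

- $V(\ell\delta_0)\uparrow\mathcal W$ as $\ell\to\infty$.
- $\mathcal W$ is the only nonnegative solution that, as $t\to0$, vanishes away from the origin and has diverging mass near it.
- $F$ is smooth, even and positive, and $F(\xi)\sim c|\xi|e^{-\xi^2/2}$.

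By the Liouville–Green approximation, solutions of $\psi''-\xi\psi'+2(\lambda_0-F)\psi=0$ behave at infinity like $|\xi|^{2\lambda_0}$ or like $|\xi|^{-2\lambda_0-1}e^{\xi^2/2}$. Only the first behaviour is square integrable for the Gaussian measure. The function $t^{\lambda_0}\psi_0(x/\sqrt t)$ solves $\partial_t\chi+\frac12\chi''=\mathcal W\chi$. Interior parabolic estimates for this equation and for (5.1) therefore give
$$\psi_0\asymp(1+|\xi|)^{2\lambda_0},\qquad|\psi_0^{(4)}|\le C\psi_0,\qquad|F^{(4)}|\le C(1+\xi^2)^{-2}.\tag{5.2}$$

### 5.2 The lattice equation

In the rest of Section 5 we work with the unscaled free system. Thus $\Delta$ is the Laplacian of $\mathbb Z$, $q_t$ is the random walk kernel, and $\langle\cdot,\cdot\rangle$ is a sum over $\mathbb Z$. We write $\tau=t+1$.

For one initial particle at $x$ and $\lambda\in(0,\infty]$, set
$$v^\lambda_t(x)=\mathbb E\big[1-e^{-\lambda\eta_t(0)}\big],\qquad u_t(x)=v_t^\infty(x)=\mathbb P(\eta_t(0)>0).$$
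Then $v^\lambda$ solves the lattice version of (5.1) with $v_0^\lambda=(1-e^{-\lambda})\mathbf 1_{\{0\}}$.

**Lemma 5.1.**

(a) *$v_t^\lambda(x)\le u_t(x)\le C\tau(\tau+x^2)^{-2}$.*

(b) *If $N\to\infty$ through the reals and $N(1-e^{-\lambda_N})\to\ell\in(0,\infty]$, then $N^2v^{\lambda_N}_{N^2t}(Nx)\to V_t(\ell\delta_0)(x)$, read as $\mathcal W_t(x)$ if $\ell=\infty$. The convergence is locally uniform on $(0,\infty)\times\mathbb R$, and the first difference quotients in $x$ converge as well.*

(c) *$u_t$ is nonincreasing on $\{x\ge0\}$, and $F'<0$ on $(0,\infty)$.*

*Proof.* For $\bar u=C_0\tau(\tau+x^2)^{-2}$ we have
$$\partial_t\bar u-\tfrac12\Delta\bar u\ge C_0(x^2-C\tau)(\tau+x^2)^{-3},$$
with $C$ independent of $C_0$. Where the right side is negative, it is absorbed by $\frac12\bar u^2$ once $C_0$ is large. So $\bar u$ is a supersolution, which proves (a).

By (a), the rescaled functions are bounded away from $t=0$. Duhamel's formula makes them and their difference quotients equicontinuous there. Every limit point solves (5.1) and vanishes as $t\to0$ away from the origin. If $\ell<\infty$, the bound $v^\lambda\le(1-e^{-\lambda})q$ lets us pass to the limit in the integral equation, and the limit is $V(\ell\delta_0)$. If $\ell=\infty$, the limit dominates every $V(\ell'\delta_0)$, so it is $\mathcal W$.

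The difference $u_t(x)-u_t(x+1)$ solves a linear equation and is odd about $-\frac12$. Hence it stays nonnegative for $x\ge0$. Its limit $-\partial_x\mathcal W$ is positive for $x>0$ by the strong maximum principle. ∎

From now on $\lambda\in(0,1]\cup\{\infty\}$. Taking $N=\sqrt t$ in Lemma 5.1 shows that for each $\varepsilon>0$ there is $B$ with
$$\tau\|v^\lambda_t-\mathcal W_\tau\|_\infty\le\varepsilon\qquad\text{for }t\ge t_1:=B\max(1,\lambda^{-2}).\tag{5.3}$$
For $\lambda\le1$ put $f_\lambda(n)=e^{-\lambda n}\mathbf 1_{n>0}$ and $d^\lambda=u-v^\lambda$. Thus $d_t^\lambda(x)=\mathbb Ef_\lambda(\eta_t(0))$.

**Lemma 5.2.** *There are $c_k>0$ such that $c(\lambda):=\sum_kc_ke^{-\lambda k}\asymp\lambda^{-\alpha}$ on $(0,1]$, and*
$$d^\lambda_t(x)\le C\lambda^{-\alpha}\tau^{-\alpha/2}(\tau+x^2)^{-1},\qquad N^{2+\alpha}d^\lambda_{N^2t}(Nx)\to c(\lambda)\Psi_t(x).\tag{5.4}$$
*The convergence is locally uniform on $(0,\infty)\times\mathbb R$.*

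*Proof.* Let $\chi_t(x)=\tau^{\lambda_0}\psi_0(x/\sqrt\tau)$. By (5.2),
$$\big|\partial_t\chi+\tfrac12\Delta\chi-\mathcal W_\tau\chi\big|\le C\tau^{-2}\chi,\qquad\chi\ge c\tau^{\lambda_0}.\tag{5.5}$$

*Step 1: a rate in (5.3).* The error $z=z^\lambda=v^\lambda-\mathcal W_\tau$ satisfies
$$\partial_tz=\tfrac12\Delta z-(\mathcal W_\tau+\tfrac12z)z+\tfrac12(\Delta\mathcal W_\tau-\mathcal W_\tau'').$$
The last term is at most $C\tau^{-3}(1+x^2/\tau)^{-2}$ in absolute value. Hence $y=\langle|z|,\chi\rangle$ satisfies
$$y'\le\big(C\tau^{-2}+\|z\|_\infty\big)y+C\tau^{\lambda_0-5/2}.$$
Lemma 5.1(a) gives $y(t_1)\le Ct_1^{\alpha/2}$. Using (5.3) with $\varepsilon=\alpha/4$, we get $y(t)\le Ct_1^{\alpha/2}(t/t_1)^{\alpha/4}$ for $t\ge t_1$.

Now $|z|$ is a subsolution of the heat equation with source $C\tau^{-3}$. So for $t\ge2t_1$,
$$\|z_t\|_\infty\le C\tau^{-1/2}\|z_{t/2}\|_1+C\tau^{-2}\le C\tau^{-1}(t_1/t)^{\alpha/4}.$$
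Therefore $\int_{t_1}^\infty\|z^\lambda_t\|_\infty dt\le C$, uniformly in $\lambda$.

*Step 2: the amplitude.* The function $d=d^\lambda$ solves
$$\partial_td=\tfrac12\Delta d-\big(\mathcal W_\tau+\tfrac12(z^\infty+z^\lambda)\big)d.$$
By (5.5) and Step 1, $\log\langle d_t,\chi_t\rangle$ has total variation at most $C$ on $[t_1,\infty)$. So $\langle d_t,\chi_t\rangle$ has a limit $c(\lambda)\asymp\langle d_{t_1},\chi_{t_1}\rangle$.

For $t\le t_1$ we have $\langle d_t,\chi_t\rangle\le\langle u_t,\chi_t\rangle\le C\lambda^{-\alpha}$. As $\lambda\to0$, Lemma 5.1 gives
$$t_1^{-\alpha/2}\langle d_{t_1},\chi_{t_1}\rangle\to\int\big(\mathcal W_1-V_1(\sqrt B\delta_0)\big)\psi_0>0.$$
Hence $c(\lambda)\asymp\lambda^{-\alpha}$ and $\|d_t\|_1\le C\lambda^{-\alpha}\tau^{-\lambda_0}$.

Since $d$ is a subsolution of the heat equation and $\lambda_0<1$, integrating in time yields
$$\langle d_t,x^{2j}\rangle\le C\lambda^{-\alpha}\tau^{j-\lambda_0},\qquad j=0,1,2.\tag{5.6}$$
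The first part of (5.4) follows from (5.6), the inequality $d_t\le q_{t/2}*d_{t/2}$, and $q_t(x)\le C\tau^{1/2}(\tau+x^2)^{-1}$.

The function $d^\lambda$ is a power series in $e^{-\lambda}$ with coefficients $p^{(k)}_t(x)=\mathbb P(\eta_t(0)=k)\ge0$. By Vitali's theorem, $c_k=\lim_t\langle p^{(k)}_t,\chi_t\rangle$ exists and $c(\lambda)=\sum c_ke^{-\lambda k}$. Comparing coefficients gives $\partial_tp^{(k)}\ge\frac12\Delta p^{(k)}-up^{(k)}$. Then (5.5) and Step 1 show that $c_k>0$.

*Step 3: the profile.* The rescaled functions in (5.4) are bounded and equicontinuous away from $t=0$. A limit point $\tilde d$ solves $\partial_t\tilde d=\frac12\tilde d''-\mathcal W\tilde d$. Put
$$\pi_s(\xi)=t^{\lambda_0+1/2}\,\tilde d_t(\sqrt t\,\xi)\,\psi_0(\xi),\qquad t=e^s,\ s\in\mathbb R.$$
By (5.6) and (5.2), the densities $\pi_s$ have mass $c(\lambda)$ and form a tight family. They evolve under the diffusion with generator $\frac12\partial^2+(\psi_0'/\psi_0-\xi/2)\partial$. This diffusion is ergodic, with invariant density $\psi_0^2p_1$. Starting it at a time $s'\to-\infty$ gives $\pi_s=c(\lambda)\psi_0^2p_1$, that is, $\tilde d=c(\lambda)\Psi$. ∎

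The next bound holds for all initial configurations. It is essential to sum over $x$, because $\Psi_t/\mathcal W_t$ is unbounded.

**Lemma 5.3.** *For every initial configuration, $\lambda\in(0,1]$, $t\ge0$, and interval $I$ of length at most $2\sqrt\tau$,*
$$\sum_{x\in I}\mathbb E^0f_\lambda(\eta_t(x))\le C\lambda^{-\alpha}\tau^{(1-\alpha)/2}.$$

*Proof.* Fix a large $B$. The claim is trivial for $t\le B\lambda^{-2}$, so assume the opposite. Let $j=\lceil B'\lambda^{-\alpha}\tau^{(1-\alpha)/2}\rceil$, where $B'$ is large depending on $B$. Note that $j\ge B'/\lambda$. We claim that
$$v^\lambda_s(x)\ge u_s(x+j)\qquad\text{for }s\le t,\ x\ge\lfloor\sqrt s\rfloor.\tag{5.7}$$
Both sides solve the same equation, and the right side vanishes at $s=0$. By comparison it suffices to check (5.7) at $x=\lfloor\sqrt s\rfloor$.

Suppose first that $s\le B\lambda^{-2}$. Since $\|v^\lambda_r\|_\infty\le C\lambda r^{-1/2}$, the Feynman–Kac formula gives
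$$v_s^\lambda(x)\ge c(B)\lambda q_s(x)\ge c(B)\lambda(s+1)^{-1/2}.$$
On the other hand $u_s(x+j)\le C(s+1)j^{-4}$, which is smaller when $B'$ is large.

If $s\ge B\lambda^{-2}$, then Lemma 5.1(b),(c) gives $u_s(x)-u_s(x+j)\ge c\min(j,\sqrt s)\,s^{-3/2}$. By (5.4),
$$d_s^\lambda(x)\le C\lambda^{-\alpha}s^{(1-\alpha)/2}s^{-3/2}\le C\min\big(j/B',\,B^{-\alpha/2}\sqrt s\big)s^{-3/2}.$$
This proves (5.7).

Split the initial particles into those within distance $\sqrt\tau$ of $I$, those further left, and those further right. Since $f_\lambda$ is subadditive, we may treat the three groups separately. For a group with positions $x_i$,
$$\mathbb E^0f_\lambda(\eta_t(x))=\prod_i\big(1-v^\lambda_t(x-x_i)\big)-\prod_i\big(1-u_t(x-x_i)\big).\tag{5.8}$$

For the left group, call the second product $\Pi(x)\in[0,1]$. By (5.7), the expression (5.8) is at most $\Pi(x+j)-\Pi(x)$. The sum over $I$ telescopes and is at most $j$. The right group is symmetric.

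For a central group of $n$ particles, (5.3) gives $v_t^\lambda(x-x_i)\ge c/\tau$. So (5.8) is at most
$$n\|d_t^\lambda\|_\infty(1-c/\tau)^{n-1}\le C\lambda^{-\alpha}\tau^{-\alpha/2}.$$
Summing over $I$ completes the proof. ∎

## 6 Coupling

We return to rescaled variables, assume (K), and often drop the superscript $N$. Constants may depend on $K$, $\gamma$ and a fixed time horizon.

### 6.1 Clusters

We build two systems $X$ and $X'$ from one pool of particles that move and branch freely. Each particle of the pool belongs to one, both or neither of the systems, and its offspring inherit this status. A particle removed by an event stays in the pool. Particles may be *marked*, and marks are inherited too. The descendants of a particle, from the moment it is marked, form a *cluster*. A cluster is a free branching random walk.

We use two couplings.

* **Coupling I.** $X$ is perturbed, $X'$ is free, and they start from the same configuration. Every event marks the particle it creates or removes, and starts a cluster.
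* **Coupling II.** Both systems are perturbed. The particles in which they initially differ are marked, and each starts a cluster. At sites without marked particles, events are performed jointly. At the other sites the two systems perform their events separately. Each such *solo* event marks the particle concerned and starts a cluster.

In both couplings, $X$ and $X'$ agree at all sites not occupied by a cluster. Each is a Markov process in the joint filtration.

Let $Z$ be a cluster born at $(r,z)$, and let $Q_\rho=[r,r+\rho^2]\times[z-\rho,z+\rho]$. Let $T_\rho$ be the first time that $Z$ occupies a space-time point outside $Q_\rho$. Then
$$\mathbb P(Z_{r+t}\ne0\mid\mathcal F_r)\le2m/t,\qquad\mathbb P(T_\rho<\infty\mid\mathcal F_r)\le Cm\rho^{-2}.\tag{6.1}$$
Indeed, the survival probability equals $(1+N^2t/2)^{-1}$. On $\mathbb Z$, the probability of ever entering a half-line at distance $y$ is the minimal solution of $\Delta f=f^2$ with $f(0)=1$, and $C(y+1)^{-2}$ is a supersolution.

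For $Y\in\{X,X'\}$, let $\bar A^Y_Z$ be the restriction of $\bar A^Y$ to the space-time points occupied by $Z$. An occupied point outside $Q_\rho$ has time at least $T_\rho$. Hence, with $\rho$ running over $2^j/N$, $j\ge0$,
$$\bar A^Y_Z\le\bar A^Y\big|_{Q_{1/N}}+\sum_\rho\mathbf 1_{T_\rho<\infty}\;\bar A^Y\big|_{Q_{2\rho}\cap\{s\ge T_\rho\}}.\tag{6.2}$$
Each term can be estimated by the strong Markov property at $T_\rho$, however $Y$ and $Z$ depend on each other.

### 6.2 Moment bounds

**Lemma 6.1.** *The perturbed system satisfies*
$$\kappa(\rho):=\sup_{\mu,x}\mathbb E_\mu\bar A\big([0,\rho^2]\times[x-\rho,x+\rho]\big)\le C\rho^{2+\gamma},\qquad1/N\le\rho\le2.$$

*Proof.* Clearly $\kappa$ is finite, $\kappa(1/N)\le3KN^{-2-\gamma}$ and $\kappa(2\rho)\le8\kappa(\rho)$. For dyadic $\rho\le1$ let
$$S(\rho)=\sum_{\rho'\le\rho}\kappa(\rho')/\rho'^2,\qquad Q=[0,\rho^2]\times[x-\rho,x+\rho].$$
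Use Coupling I. For a cluster born at $(r,z)$,
$$\mathbb E[\bar A^X_Z(Q)\mid\mathcal F_r]\le Cm\,S(\rho)\,(1+|z-x|/\rho)^{-2}.$$
If $|z-x|\le3\rho$, this follows from (6.1) and (6.2), with all points outside $Q_\rho$ treated together at time $T_\rho$. Otherwise, $Z$ cannot reach $Q$ before $T_{|z-x|/2}$, and we use (6.1) directly.

Now $\bar A^X\le\bar A^{X'}+\sum_Z\bar A^X_Z$, and clusters are born with intensity $m^{-1}\bar A^X$. Summing over the translates of $Q$ in space gives
$$\kappa(\rho)\le K\rho^{2+\gamma}+CS(\rho)\kappa(\rho).$$
Suppose $\kappa(\rho')\le3K\rho'^{2+\gamma}$ for all dyadic $\rho'<\rho$. Then $S(\rho)\le C\rho^\gamma$ by the doubling bound. So $\kappa(\rho)\le3K\rho^{2+\gamma}$, provided $\rho$ is below a fixed $\rho_0>0$. Induction and the doubling bound finish the proof. ∎

Cover $\mathbb R$ by intervals of length $\sqrt t$. Khasminskii's lemma then gives, for both the free and the perturbed system,
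$$\|\bar A_t(\varrho)\|_{L^p}\le C_p\,t^{(1+\gamma)/2},\qquad m\le t\le1,\tag{6.3}$$
uniformly in the initial configuration. It also bounds the $L^p$ norm of $\bar A$ on any box of size $\rho$ by $C_p\rho^{2+\gamma}$.

**Lemma 6.2.** *Let $w\in\{\varrho,\vartheta\}$ and $m\le t\le1$. In either coupling, a cluster born at $(r,z)$ satisfies*
$$\mathbb E\Big[\int_r^{r+t}\!\!\int w\,d\bar A^Y_Z\;\Big|\;\mathcal F_r\Big]\le Cm\,t^{\gamma/2}w(z).$$

*Proof.* Use (6.1), (6.2) and Lemma 6.1. The first term of (6.2) and the terms with $\rho\le\sqrt t$ contribute at most $Cm\,w(z)\sum_{\rho\le\sqrt t}\rho^\gamma$.

For $\rho>\sqrt t$, cover $Q_{2\rho}\cap\{s\le r+t\}$ by boxes of size $\sqrt t$. The contribution is at most
$$Cm\rho^{-2}t^{(1+\gamma)/2}\int_{|y-z|\le4\rho}w(y)\,dy\le Cm\,t^{(1+\gamma)/2}\,w(z)\,(\rho^{-1}+\rho^{-1/2}).$$
For the last inequality, note that $w\asymp w(z)$ on the range of integration if $8\rho\le1+|z|$. Otherwise use $\int w<\infty$ and $w(z)\ge c(1+\rho)^{-3/2}$. Now sum over $\rho$. ∎

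Applying Lemma 6.2 to every cluster of Coupling I gives, for $|\phi|\le\varrho$ and $m\le t\le1$,
$$\big|\mathbb E_\mu A_t^\pm(\phi)-\mathbb E^0_\mu A^\pm_t(\phi)\big|\le Ct^{\gamma/2}\,\mathbb E_\mu\bar A_t(\varrho).\tag{6.4}$$

For a test function $\phi$,
$$\langle X_t,\phi\rangle=\langle X_0,\phi\rangle+\int_0^t\langle X_s,\tfrac12\Delta_N\phi\rangle ds+A^+_t(\phi)-A_t^-(\phi)+M_t(\phi).\tag{6.5}$$
Here $\Delta_N$ is the rescaled lattice Laplacian. The martingale $M(\phi)$ has jumps $O(m)$ and bracket
$$\int_0^t\langle X_s,\phi^2+O(m)|\nabla_N\phi|^2\rangle ds+m\bar A_t(\phi^2).$$
Take $\phi=\varrho$ and use (6.3). Then $\sup_{s\le t}\langle X_s,\varrho\rangle$ has bounded moments, uniformly over $N$ and $X_0\in\mathcal M_R$. Moreover, if $X^N_0\to\mu$ and $s_N\to0$, then $X^N_{s_N}\to\mu$ in probability.

### 6.3 Differentiability of the semigroup

Let $Z^x$ be a cluster born at $(0,x)$, and set
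$$G^{x,\sigma}(\mu)=m^{-1}\mathbb E\big[G(\mu+Z^x_\sigma)-G(\mu)\big].$$

**Lemma 6.3.** *There is $\sigma_0>0$ such that the following hold for large $N$.*

(a) *$\|P^N_tG\|\le C\|G\|$ on bounded time intervals.*

(b) *$|D_xP^N_\sigma G-P^N_\sigma G^{x,\sigma}|\le C\sigma^{\gamma/2}\vartheta(x)\|G\|$ for $m\le\sigma\le\sigma_0$.*

(c) *$\|G^{x,\sigma}\|\le4\|G\|/\sigma$ and $\|G^{x,\sigma}-G^{y,\sigma}\|_\infty\le C\sigma^{-3/2}|x-y|\,\|G\|_\infty$.*

*Proof.* Use Coupling II, started from $\mu$ and $\mu'$. Let $J$ be the expectation of $m\sum\vartheta(z)$, summed over the locations $z$ of solo events up to time $\sigma$. It is finite, because the rates are bounded for fixed $N$.

Solo events have intensity at most $m^{-1}\sum_Z(\bar A^X_Z+\bar A^{X'}_Z)$. So Lemma 6.2 gives
$$J\le C\sigma^{\gamma/2}\big(\langle|\mu-\mu'|,\vartheta\rangle+J\big).$$
For $\sigma\le\sigma_0$ it follows that $J\le C\sigma^{\gamma/2}\langle|\mu-\mu'|,\vartheta\rangle$.

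A cluster born at $z$ has expected $\vartheta$-mass at most $Cm\vartheta(z)$, and $|X-X'|$ is dominated by the sum of all clusters. This proves (a) up to time $\sigma_0$, and then in general by iteration.

Now let $\mu'=\mu+m\delta_x$. Then $|X'-X-Z^x|$ is dominated by the sum of the clusters of solo events. Its expected $\vartheta$-mass is therefore at most $Cm\sigma^{\gamma/2}\vartheta(x)$. The processes $X$ and $Z^x$ are Markov in a common filtration and never jump together, so they are independent. This gives (b).

The first bound in (c) follows from (6.1). For the second, fix $\mu$ and decompose at the first step of the initial particle. With $\tilde Z^x$ an independent copy of $Z^x$,
$$\big(\partial_s-\tfrac12\Delta_N\big)G^{x,s}(\mu)=\frac1{2m^2}\,\mathbb E\big[G(\mu+Z^x_s+\tilde Z_s^x)-G(\mu+Z_s^x)-G(\mu+\tilde Z_s^x)+G(\mu)\big].$$
The bracket vanishes unless both clusters survive, so the right side is at most $8\|G\|_\infty/s^2$ in absolute value. Also $|G^{x,s}|\le4\|G\|_\infty/s$. Apply Duhamel's formula on $[\sigma/2,\sigma]$ and the gradient estimate for the random walk kernel. ∎

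**Proposition 6.4.** *Let $G=e^{-\langle\cdot,\phi\rangle}$ with $\phi\in C_c^+$, and let $U^N_t=P^N_tG$. Along a subsequence there are functions $U$ and $U'$ such that*
$$U^N_{t_N}(\mu_N)\to U_t(\mu),\qquad D_{x_N}U^N_{t_N}(\mu_N)\to U'_t(\mu,x)$$
*whenever $t_N\to t>0$, $\mu_N\to\mu$ and $x_N\to x$. The function $U$ is continuous on $[0,\infty)\times\mathcal M_R$, with $U_0=G$. The function $U'$ is continuous on $(0,\infty)\times\mathcal M_R\times\mathbb R$. On bounded time intervals $\|U_t\|\le C$ and $|U'|\le C\vartheta$. For finite measures $\omega$,*
$$U_t(\mu+\omega)-U_t(\mu)=\int_0^1\langle\omega,U'_t(\mu+a\omega,\cdot)\rangle\,da.\tag{6.6}$$

*Proof.* Call a sequence of functions *asymptotically equicontinuous* if the difference of its values along any two sequences of arguments with the same limit tends to zero. By the Arzelà–Ascoli argument, it suffices to prove this property for $U^N$ and $DU^N$.

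Let $G_N$ be any functions with $\|G_N\|\le1$. By Lemma 6.3, for $t\ge\sigma$,
$$\big|D_xP^N_tG_N-P_\sigma^N\big((P^N_{t-\sigma}G_N)^{x,\sigma}\big)\big|\le C\sigma^{\gamma/2}.\tag{6.7}$$
The second term is Lipschitz in $x$, with a constant depending only on $\sigma$. As $\sigma$ is arbitrary, $D_xP_t^NG_N(\mu)$ is asymptotically equicontinuous in $x$. This holds uniformly in $\mu$ and locally uniformly in $t>0$.

Next let $\mu_N,\mu_N'\to\mu$. Divide a large interval into short ones whose endpoints are not charged by $\mu$. In each short interval, pair particles of $\mu_N$ with particles of $\mu'_N$. Only a mass $o(1)$ remains unpaired. Moving one particle from $x$ to $y$ changes $P^N_tG_N$ by $m(D_y-D_x)P^N_tG_N$, evaluated at the configuration without that particle. The unpaired particles, and those outside the large interval, are controlled by Lemma 6.3(a) and $\vartheta=o(\varrho)$. Hence $P^N_tG_N$ is asymptotically equicontinuous in $\mu$.

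The same then holds in $t$, by $P^N_{t+s}=P^N_sP^N_t$ and the observation after (6.5). For $G_N=G$, that observation also gives continuity at $t=0$.

Return to (6.7) with $G_N=G$. By Lemma 6.3(c), the previous step applies to $(U^N_{t-\sigma})^{x,\sigma}$. So the second term in (6.7) is asymptotically equicontinuous in $\mu$. It is so in $t>\sigma$ as well, because $U^N$ is, and because $X_\sigma+Z^x_\sigma$ has tight $\varrho$-mass given $Z^x_\sigma\ne0$. Letting $\sigma\to0$ proves the claim for $DU^N$.

Finally, (6.6) follows by adding an approximation of $\omega$ particle by particle, in many equal portions. ∎

## 7 Proof of Weak Existence

Let $X_0^N\to\mu$. By (6.3), (6.5) and Aldous' criterion, the triples $(X^N,A^{N,+},A^{N,-})$ are tight, with continuous limit points. Let $(X,A^+,A^-)$ be one of them. The moment bounds allow us to pass to the limit in (6.5). This gives Definition 3.1(b) and the required integrability.

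To prove (a), fix $\phi$ and one of the two signs, and let
$$\Gamma_s=A^{N,\pm}_{s+\delta}(\phi)-A^{N,\pm}_s(\phi).$$
For $\delta\ge m$ we make three approximations.

1. By (6.3), $\delta^{-1}\int_0^t\Gamma_s\,ds$ differs from $A_t^{N,\pm}(\phi)$ by $O(\delta^{(1+\gamma)/2})$ in $L^1$.
2. The variables $\Gamma_s-\mathbb E[\Gamma_s|\mathcal F_s]$ are orthogonal at times more than $\delta$ apart. By (6.3),
$$\Big\|\delta^{-1}\int_0^t\big(\Gamma_s-\mathbb E[\Gamma_s|\mathcal F_s]\big)ds\Big\|_{L^2}\le C\delta^{-1/2}\delta^{(1+\gamma)/2}=C\delta^{\gamma/2}.$$
3. By (6.4), replacing $\mathbb E[\Gamma_s|\mathcal F_s]$ with $\mathbb E^0_{X^N_s}A^{N,\pm}_\delta(\phi)$ costs at most $C\delta^{\gamma/2}\,\mathbb E\bar A^N_{t+\delta}(\varrho)$ in $L^1$.

Let $N\to\infty$, using (3.1), Skorohod's representation and Fatou's lemma. We obtain
$$\mathbb E\Big|A_t^\pm(\phi)-\int_0^t\!\!\int\phi(x)\,\Phi^\pm_{[\delta]}(X_s,x)\,dx\,ds\Big|\le C\delta^{\gamma/2}.$$
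Thus every limit point solves $\mathrm{MP}(\Phi^+,\Phi^-)$. ∎

## 8 Proof of Weak Uniqueness

Let $\mathbb N^r_x$ be the canonical measure of SBM at time $r$, characterized by
$$\int\big(1-e^{-\langle\omega,\phi\rangle}\big)\,\mathbb N^r_x(d\omega)=V_r(\phi)(x).$$
Its mean measure is $p_r(x-y)\,dy$. As in (6.1), it gives mass at most $2/r$ to $\{\omega\ne0\}$, and mass at most $C\rho^{-2}$ to measures that charge $\{|y-x|>\rho\}$; see [P]. Define
$$\mathbb D^r_xG(\mu)=\iint\big[G(\mu'+\omega)-G(\mu')\big]\,P^0_r(\mu,d\mu')\,\mathbb N_x^r(d\omega).$$
For $r\le1$ we have $|\mathbb D^r_xG|\le C\vartheta(x)\operatorname{Lip}G$.

**Lemma 8.1.** *Let $X$ be a process as in Definition 3.1 that satisfies (b), for a signed measure $A$ that is continuous in time and has $\mathbb E|A|_t(\varrho)<\infty$. Let $\|G\|<\infty$, with $G$ continuous on each $\mathcal M_R$. Then*
$$\mathbb E[G(X_{s+\sigma})|\mathcal F_s]-P^0_\sigma G(X_s)=\mathbb E\Big[\int_s^{s+\sigma}\!\!\int\mathbb D_x^{s+\sigma-r}G(X_r)\,A(dr,dx)\;\Big|\;\mathcal F_s\Big].$$

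*Proof.* Fix $s'\in(s,s+\sigma)$. Consider the same identity with $G(X_{s+\sigma})$ replaced by $P^0_{s+\sigma-s'}G(X_{s'})$, and with the integral stopped at $s'$. For $G=e^{-\langle\cdot,\phi\rangle}$ it is Itô's formula applied to $e^{-\langle X_r,V_{s+\sigma-r}(\phi)\rangle}$.

Restrict to functions $G$ that depend only on $\mu|_{(-R,R)}$. The bounds on $\mathbb N_x^r$ give $|\mathbb D^{s+\sigma-r}_xG|\le C(R,s')\|G\|_\infty\varrho(x)$ for $r\le s'$. So the identity extends to all bounded measurable $G$ of this kind, by the monotone class theorem.

Apply it to $G(\zeta_R\,\cdot)$, where $\zeta_R\uparrow1$ are cutoff functions. Then let $R\to\infty$ and $s'\uparrow s+\sigma$, using dominated convergence. ∎

Fix $G$, $U$ and $U'$ as in Proposition 6.4. Write $\Phi=\Phi^+-\Phi^-$ and $\bar\Phi=\Phi^++\Phi^-$.

**Lemma 8.2.** *Let $R,\varepsilon>0$ and $0<t_0<T$. For all small $\sigma$, all $t\in[t_0,T]$ and all $\mu\in\mathcal M$,*
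$$\Big|\frac{U_t(\mu)-P^0_\sigma U_{t-\sigma}(\mu)}\sigma-\int\Phi_{[\sigma]}(\mu,x)U_t'(\mu,x)\,dx\Big|\le\varepsilon+\big(\varepsilon+C\mathbf 1_{\mu\notin\mathcal M_R}\big)\int\bar\Phi_{[\sigma]}(\mu,x)\varrho(x)\,dx,$$
*where $C$ does not depend on $R$ or $\varepsilon$.*

*Proof.* Let $\mu_N\to\mu$, with $\langle\mu_N,\varrho\rangle\to\langle\mu,\varrho\rangle$. By Duhamel's formula, $U^N_t(\mu_N)-P^{0,N}_\sigma U^N_{t-\sigma}(\mu_N)$ equals
$$\mathbb E^0_{\mu_N}\int_0^\sigma\!\!\int\Big[D_xU^N_{t-r}(X_r)\,A^{N,+}(dr,dx)-D_xU^N_{t-r}(X_r-m\delta_x)\,A^{N,-}(dr,dx)\Big].$$
We replace both derivatives by $D_xU^N_t(\mu_N)$. The error is always at most $C\,\mathbb E^0_{\mu_N}\bar A^N_\sigma(\varrho)$.

For $\mu\in\mathcal M_R$ we can do better. By Proposition 6.4 and compactness, there are $\varepsilon'>0$ and $\phi_1,\dots,\phi_k\in C_c^\infty$, independent of $\mu$ and $t$, with the following property. Let $S$ be the first time that $X_r\notin\mathcal M_{R+1}$ or $|\langle X_r-\mu_N,\phi_i\rangle|>\varepsilon'$ for some $i$. Then, for small $\sigma$ and large $N$, the replacement changes the integrands by at most $\varepsilon\varrho(x)$ before $S$. For large $|x|$ this uses $\vartheta=o(\varrho)$.

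Doob's inequality gives $\mathbb P^0_{\mu_N}(S\le\sigma)\le C(R,\varepsilon)\sigma$. By (6.3) and the strong Markov property, the times after $S$ contribute at most $C(R,\varepsilon)\sigma^{1+(1+\gamma)/2}$. This is at most $\varepsilon\sigma$ for small $\sigma$.

Now let $N\to\infty$. Use (3.1), Proposition 6.4, and the classical convergence of the free system to SBM [P]. ∎

*Proof of Theorem 3.2.* Let $X$ be any solution of $\mathrm{MP}(\Phi^+,\Phi^-)$. Fix $s_1<s_2<t$ and a bounded $\mathcal F_{s_1}$-measurable variable $\Xi$. The function
$$f(s)=\mathbb E[\Xi\,U_{t-s}(X_s)]$$
is continuous on $[s_1,t]$. Write $\sigma^{-1}\int_{s_1}^{s_2}(f(s+\sigma)-f(s))\,ds=I_\sigma-J_\sigma$, where
$$I_\sigma=\frac1\sigma\int_{s_1}^{s_2}\mathbb E\big[\Xi\,\big(U_{t-s-\sigma}(X_{s+\sigma})-P^0_\sigma U_{t-s-\sigma}(X_s)\big)\big]ds,$$
$$J_\sigma=\frac1\sigma\int_{s_1}^{s_2}\mathbb E\big[\Xi\,\big(U_{t-s}(X_s)-P^0_\sigma U_{t-s-\sigma}(X_s)\big)\big]ds.$$
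We show that both converge, as $\sigma\to0$, to
$$\mathbb E\Big[\Xi\int_{s_1}^{s_2}\!\!\int U'_{t-r}(X_r,x)\,A(dr,dx)\Big].\tag{8.1}$$

Under the probability measure $\omega(dy)\mathbb N^r_x(d\omega)$, the pair $(y,\langle\omega,1\rangle)$ tends to $(x,0)$ as $r\to0$. So (6.6) gives $\mathbb D^r_xU_{t'}(\mu)\to U'_{t''}(\mu,x)$ as $r\to0$ and $t'\to t''>0$. By Lemma 8.1, Fubini's theorem and dominated convergence, $I_\sigma$ tends to (8.1).

By Definition 3.1(a), the measures $\varrho(x)\Phi^\pm_{[\sigma]}(X_s,x)\,ds\,dx$ on $[s_1,s_2]\times\mathbb R$ converge weakly in probability to $\varrho A^\pm$. Their masses converge in $L^1$. The function $U'_{t-s}(X_s,x)/\varrho(x)$ is bounded and continuous. Lemma 8.2 therefore shows that $J_\sigma$ tends to (8.1), up to an error of at most
$$C\varepsilon\big(1+\mathbb E\bar A_t(\varrho)\big)+C\,\mathbb E\Big[\bar A_t(\varrho);\ \sup_{s\le t}\langle X_s,\varrho\rangle>R\Big],\qquad\bar A=A^++A^-.$$
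This vanishes as $\varepsilon\to0$ and $R\to\infty$.

Hence $f(s_2)=f(s_1)$. Letting $s_2\uparrow t$ gives
$$\mathbb E\big[e^{-\langle X_t,\phi\rangle}\,\big|\,\mathcal F_{s_1}\big]=U_{t-s_1}(X_{s_1}).$$
The function $U$ was constructed without reference to $X$. So all solutions are Markov with the same transition function. Together with Section 7, this proves the theorem. ∎

## 9 Proofs of Theorems 1.1–1.3

### 9.1 The conditions for the boundary local time

Let $h_N^\pm$ be as in Theorem 1.2, and put $b^\pm=\sum_kc_kg^\pm(k)$. For $n\ge k\ge1$,
$$n^{-\beta}\asymp\int_0^{1/k}\lambda^{\beta-1}f_\lambda(n)\,d\lambda,\tag{9.1}$$
with constants depending only on $\beta>0$. With $k=1$ and $c(\lambda)\asymp\lambda^{-\alpha}$, this shows that $\sum c_nn^{-\beta}$ converges exactly when $\beta>\alpha$.

By Lemma 5.3, for $r\ge1$ and any interval $I$ of length $2r$,
$$\int_0^{r^2}\sum_{x\in I}\mathbb E^0f_\lambda(\eta_t(x))\,dt\le C\lambda^{-\alpha}r^{3-\alpha}.$$
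Take $r=N\rho$, integrate against $\lambda^{\beta-1}d\lambda$ over $(0,1]$, and multiply by $N^{\alpha-3}$. This gives (K) with $\gamma=1-\alpha$.

For (C), let $t_N$, $\mu_N$ and $x_N$ converge. In (5.8), the second product tends to $e^{-\langle\mu,\mathcal W_t(x-\cdot)\rangle}$ by Lemma 5.1. By (5.4), the ratio of the two products is
$$1+N^{-\alpha}\big(c(\lambda)\langle\mu,\Psi_t(x-\cdot)\rangle+o(1)\big).$$
Hence $N^\alpha\mathbb E^0_{\mu_N}f_\lambda(n_{t_N}(x_N))\to c(\lambda)\Lambda_t(\mu,x)$. Vitali's theorem gives
$$N^\alpha\,\mathbb P^0_{\mu_N}\big(n_{t_N}(x_N)=k\big)\to c_k\Lambda_t(\mu,x),\qquad k\ge1.$$
The bound in (5.4) also gives $N^\alpha\mathbb E^0_{\mu_N}f_\lambda(n_{t_N}(x_N))\le C\lambda^{-\alpha}$ along the sequence. By (9.1), occupation numbers above $k$ contribute $O(k^{\alpha-\beta})$. Thus (C) holds with $\Phi^\pm=b^\pm\Lambda$.

### 9.2 Proof of Theorems 1.1 and 1.2

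If $b^++b^->0$, the solutions of $\mathrm{MP}(b^+\Lambda,b^-\Lambda)$ are exactly the weak solutions of (1.1) with $b=b^+-b^-$. Every real $b$ arises in this way, with $g^\pm$ multiples of $\mathbf 1_{\{1\}}$. So Theorem 3.2 gives existence, uniqueness, the Markov property and Theorem 1.2. In the remaining case $g^\pm=0$ the limit is SBM, which is the solution for $b=0$.

The moment bounds after (6.3) pass to the limit. Thus $\|L(Q)\|_{L^p}\le C_p\rho^{2+\gamma}$ for every parabolic box $Q$ of size $\rho\le1$. Consider the drift term of the mild equation,
$$(t,x)\mapsto b\int_0^t\!\!\int p_{t-s}(x-y)\,L(ds,dy).$$
At parabolic distance $\rho$ from its pole, the heat kernel is $O(\rho^{-1})$, its space derivative is $O(\rho^{-2})$, and its time derivative is $O(\rho^{-3})$. A dyadic decomposition shows that the drift term is bounded in every $L^p$, and Lipschitz in $L^p$ for the parabolic distance. With this input, the usual moment estimates for the stochastic convolution and Kolmogorov's criterion give a continuous density; see [KS] or [P, Theorem III.4.2].

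Along a subsequence, (1.4) holds almost surely in the weak sense. Consider a point $(t,x)$ with $t>0$.

* If $X_t(x)>0$, then $\Lambda_r(X_s,y)\le Cr^{-C}e^{-c/\sqrt r}$ for $(s,y)$ near $(t,x)$ and small $r$, with random constants.
* If $X$ vanishes near $(t,x)$, then $\Lambda_r(X_s,y)\le\langle X_s,\Psi_r(y-\cdot)\rangle\to0$ uniformly near that point.

In both cases $L$ vanishes near $(t,x)$. This proves the claim about the support.

Finally, (6.4) and (3.1) give, for $t\le1$,
$$t\int\Lambda_{[t]}(\mu,x)\varrho(x)\,dx\le C\,\mathbb EL_t(\varrho).$$
The left side is positive when $\mu\ne0$. ∎

### 9.3 Proof of Theorem 1.3

Condition (K) holds trivially with $\gamma=1$. Let $X^0$ denote SBM started from $\mu$. Under the free dynamics, Lemma 5.1 shows that the Laplace transform of $n_{t_N}(x_N)/N$ converges to $e^{-\langle\mu,V_t(\ell\delta_x)\rangle}$, which is that of $X_t^0(x)$. It also shows that
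$$\mathbb P^0_{\mu_N}\big(n_{t_N}(x_N)=0\big)\to e^{-\langle\mu,\mathcal W_t(x-\cdot)\rangle}=\mathbb P(X^0_t(x)=0).$$
Hence (C) holds with $\Phi^\pm_t(\mu,x)=\mathbb E\,h^\pm(X_t^0(x))$.

By [MW1, Theorem 1.1], equation (1.2) has a weak solution $X$ started from $f$, with a continuous density. By Theorem 3.2, it suffices to verify Definition 3.1(a) for $A^\pm=h^\pm(X_s(x))\,ds\,dx$.

Let $|H|\le1$ be Lipschitz with constant $\ell$, and let $\zeta_\varepsilon$ be a mollifier centred at $x$. Apply Lemma 8.1 to $G=H(\langle\cdot,\zeta_\varepsilon\rangle)$. We have $|\mathbb D_y^rG|\le CV_r(\ell\zeta_\varepsilon)(y)$. The integral of $V_r(\ell\zeta_\varepsilon)$ is at most $\ell$, and its limit as $\varepsilon\to0$ is at most $\int\mathcal W_r=Cr^{-1/2}$.

So the law of $X_{s+\sigma}(x)$ given $\mathcal F_s$, and the law of $X^0_\sigma(x)$ started from $X_s$, differ by at most $C\sqrt\sigma$ when tested against $H$. The constant does not depend on $\ell$, so this is a bound in total variation. In particular,
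$$\big|\mathbb E[h^\pm(X_{s+\sigma}(x))\mid\mathcal F_s]-\Phi^\pm_\sigma(X_s,x)\big|\le C\sqrt\sigma.$$
Use this in place of (6.4) in the three approximations of Section 7. This gives (a) and completes the proof. ∎
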